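\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fs}{\mathfrak s}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\title[A diameter and Laplace eigenvalue estimate]{A short proof of a diameter and Laplace eigenvalue estimate for compact homogeneous Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

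\begin{abstract}
Let $G$ be a compact connected semisimple Lie group and $K$ a closed subgroup.
Lauret showed that $\lambda_1(G/K,g)\operatorname{diam}(G/K,g)^2$ stays bounded as $g$ runs over the $G$-invariant metrics, provided that the isotropy representation is multiplicity free.
We give a short proof, based on Rayleigh's principle and Brouwer's fixed point theorem, in which the isotropy representation plays no role.
With small additions, the same proof bounds this quantity on all compact connected homogeneous Riemannian manifolds of a given dimension.
This establishes the eigenvalue conjecture of Eldredge, Gordina and Saloff-Coste.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec:intro}

For a compact connected Riemannian manifold $(M,g)$ of positive dimension, write $\diam(M,g)$ for its diameter and $\lambda_1(M,g)$ for the first positive eigenvalue of its Laplace--Beltrami operator.
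When the isometry group is transitive, a theorem of Li~\cite{Li80} states that
\begin{equation*}
\lambda_1(M,g)\diam(M,g)^2\geq \pi^2/4.
\end{equation*}
The left-hand side is invariant under scaling and equals $d\pi^2$ for a round $d$-sphere, so any bound in the opposite direction has to depend at least on the dimension.
For Lie groups, such a bound was predicted by Eldredge, Gordina and Saloff-Coste~\cite{EGS18}, and Lauret~\cite[Question~1.2]{Lauret-hom} asked about homogeneous spaces.

\begin{conjecture}\label{conj:EGS}
On each compact connected Lie group $G$, the function $g\mapsto\lambda_1(G,g)\diam(G,g)^2$ is bounded on the set of left-invariant metrics.
\end{conjecture}

\begin{question}\label{question}
Does the same hold for the $G$-invariant metrics on $G/K$, for each proper closed subgroup $K$ of $G$?
\end{question}

The main theorem of \cite{Lauret-hom} (Theorem~1.4 there) answers this question when $G$ is semisimple and the isotropy representation is multiplicity free.
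It is deduced from \cite[Thm.~6.2]{Lauret-hom}, which treats, for semisimple $G$, the metrics that are diagonal with respect to a fixed decomposition of the isotropy representation.
Our aim is to give a short proof of the following statement, which contains both results.

\begin{theorem}\label{thm:semisimple}
Let $K$ be a proper closed subgroup of a compact connected semisimple Lie group $G$.
There is $C=C(G,K)>0$ such that all $G$-invariant metrics $g$ on $G/K$ satisfy
$$
\lambda_1(G/K,g)\leq \frac{C}{\diam(G/K,g)^2}.
$$
\end{theorem}

Lauret's argument orders the eigenvalues of the metric and finds the first index at which the corresponding summands become bracket generating.
It bounds the diameter by comparison with a sub-Riemannian structure, through the Chow--Rashevskii theorem.
It bounds $\lambda_1$ through the Peter--Weyl description of the spectrum and the fact that $G$ has no dense proper connected Lie subgroup.
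The constants depend on the decomposition, which is the reason for the restriction to diagonal metrics.

We use none of these tools, and we do not decompose the metric.
Suppose that $\lambda_1\to\infty$ along a sequence of metrics, and call an element of $G$ short if it moves the base point very little.
By Rayleigh's principle, the short elements become dense in $G$.
Taking commutators, we obtain short curves in enough directions to span the Lie algebra.
By Brouwer's theorem, the products of these curves fill a fixed neighborhood of the identity.
Hence every element is short, that is, the diameter tends to zero.

Adding Jordan's theorem on finite linear groups and a volume count on flat tori, we remove semisimplicity as well as the dependence on $G$ and $K$.

\begin{theorem}\label{thm:dimension}
For each $d\geq1$ there is $C=C(d)>0$ such that all compact connected homogeneous Riemannian manifolds $(M,g)$ of dimension $d$ satisfy
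$$
\lambda_1(M,g)\leq \frac{C}{\diam(M,g)^2}.
$$
\end{theorem}

Thus Conjecture~\ref{conj:EGS} is true and Question~\ref{question} has an affirmative answer.
The existence of a bound in fixed dimension is mentioned as an open problem in \cite[\S1]{Lauret-hom}.
Theorem~\ref{thm:dimension} also contains \cite[Thm.~1.6]{Lauret-hom}, on spheres and projective spaces, and needs no classification of their homogeneous metrics.
Our proof is by contradiction and provides no explicit constant.

\subsection*{Previous results}
Conjecture~\ref{conj:EGS} was obtained in \cite{EGS18} for every group whose left-invariant metrics are uniformly volume doubling, in particular for tori and $\SU(2)$.
Explicit constants for $\SU(2)$ and $\SO(3)$ appear in \cite{Lauret-SU2}.
Naturally reductive metrics on simple groups are treated in \cite{Lauret-natred}, and large families of metrics on semisimple groups in \cite{Lauret-groups}.
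Uniform doubling has since been proved in further cases; see \cite{Souris} and the references there.
We neither use nor prove uniform doubling.

The individual ingredients of our argument are classical.
Lemma~\ref{lem:sets} is the simplest form of the concentration estimate of Gromov and Milman~\cite{GromovMilman}.
Filling a neighborhood of the identity with products of commutators goes back to van der Waerden~\cite{vdW}.
Applying Brouwer's theorem to products of approximating curves is the device behind Yamabe's theorem on arcwise connected subgroups \cite{Yamabe,Goto}.
The last paragraph in the proof of Lemma~\ref{lem:directions} reproves a case of a theorem of Turing~\cite{Turing}; see also \cite{Gelander}.

\subsection*{Organization}
Section~\ref{sec:preliminaries} fixes the notation.
Section~\ref{sec:eigenvalues} extracts short elements and short directions from a large first eigenvalue, and Section~\ref{sec:diam} turns them into a diameter estimate.
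Both theorems are deduced in Section~\ref{sec:proofs}.

\section{Preliminaries}\label{sec:preliminaries}

\begin{remark}\label{rem:notation}
The following conventions are in force from now on.
\begin{itemize}
\item $G$ is a compact connected Lie group with identity $e$, Lie algebra $\fg$, and Haar probability measure $\mu$.
\item $\|\cdot\|$ is the norm of a fixed $\Ad(G)$-invariant inner product on $\fg$. Balls and limits in $G$ refer to the associated bi-invariant metric.
\item $(x,y)=xyx^{-1}y^{-1}$ is the commutator of $x,y\in G$.
\item $S$ is the commutator subgroup of $G$. It is closed and connected, and its Lie algebra $\fs$ is the direct sum of the simple ideals of $\fg$ (see \cite[Ch.~IV]{Knapp}). Thus $S=G$ when $G$ is semisimple.
\end{itemize}
\end{remark}

Let $M=G/K$, with $K$ a proper closed subgroup, carry a $G$-invariant metric $g$, and let $o=eK$.
For $x\in G$ and $X\in\fg$, put
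\begin{equation*}
\ell(x)=\dist(o,xo),\qquad |X|=\Big|\tfrac{d}{dt}\big|_{t=0}\exp(tX)o\,\Big|_g .
\end{equation*}
The seminorm $|\cdot|$ vanishes on the Lie algebra of $K$.
Since $G$ acts transitively by isometries, we have $\diam(M)=\max_G\ell$, the curve $t\mapsto\exp(tX)o$ has constant speed, and
\begin{equation}\label{eq:length}
\ell(xy)\leq\ell(x)+\ell(y),\qquad \ell(x^{-1})=\ell(x),\qquad \ell(\exp tX)\leq |t|\,|X|.
\end{equation}

The next lemma is all that we need to know about the Laplacian.

\begin{lemma}\label{lem:sets}
If $B,B'\subset G$ are compact sets of positive measure, then
$$
\dist(Bo,B'o)^2\leq\frac{1}{\lambda_1(M)\,\mu(B)\,\mu(B')}.
$$
\end{lemma}

\begin{proof}
We may assume that $\delta=\dist(Bo,B'o)$ is positive.
The function $f=\dist(\cdot,Bo)$ on $M$ is $1$-Lipschitz, vanishes on $Bo$, and is at least $\delta$ on $B'o$.
The normalized Riemannian measure $\nu$ is $G$-invariant, so it is the image of $\mu$ under $x\mapsto xo$.
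Rayleigh's principle gives
\begin{equation*}
\mu(B)\mu(B')\,\delta^2
\leq \frac12\iint \big(f(p)-f(q)\big)^2\,d\nu(p)\,d\nu(q)
\leq \frac{1}{\lambda_1(M)}\int|\nabla f|^2\,d\nu
\leq\frac1{\lambda_1(M)},
\end{equation*}
because the second term is the variance of $f$.
\end{proof}

\section{Eigenvalue estimates}\label{sec:eigenvalues}

In this section and the next, $M_n=(G/K_n,g_n)$ is a sequence of spaces as above such that
\begin{equation}\label{eq:hypothesis}
\lambda_1(M_n)\longrightarrow\infty .
\end{equation}
We write $\ell_n$ and $|\cdot|_n$ for the corresponding functions on $G$ and $\fg$.
For Theorem~\ref{thm:semisimple} it is enough to consider a constant sequence $K_n=K$.

\begin{lemma}\label{lem:dense}
Every $a\in G$ is the limit of a sequence $a_n\in G$ with $\ell_n(a_n)\to0$.
\end{lemma}

\begin{proof}
Choose closed balls $U_n\subset G$ centered at $e$, with radii tending to zero so slowly that $\lambda_1(M_n)\mu(U_n)^2\to\infty$.
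Lemma~\ref{lem:sets}, applied to $U_n$ and $aU_n$, provides $u_n,v_n\in U_n$ whose points $u_no$ and $av_no$ are at a distance tending to zero.
Take $a_n=u_n^{-1}av_n$.
\end{proof}

\begin{lemma}\label{lem:directions}
Let $P:\fg\to\fa$ be the orthogonal projection onto a simple ideal.
After passing to a subsequence, there are $X_n\in\fg$ such that $|X_n|_n\to0$ and $PX_n$ converges to some $X\neq0$.
\end{lemma}

\begin{proof}
Suppose not.
Since the unit sphere of $\fa$ is compact, there is then $c>0$ such that
\begin{equation}\label{eq:lipschitz}
\|PY\|\leq c\,|Y|_n\qquad\text{for all $Y\in\fg$ and all large $n$.}
\end{equation}
Let $\alpha(x)=\Ad(x)|_\fa$ and $H=\alpha(G)\subset\SO(\fa)$.
Identify the Lie algebra of $H$ with $\fa$, so that $d\alpha=P$, and give $H$ the bi-invariant metric defined by $\|\cdot\|$.
By \eqref{eq:lipschitz}, $P$ vanishes on the Lie algebra of $K_n$, so $\Gamma_n=\alpha(K_n)$ is finite.
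Again by \eqref{eq:lipschitz}, the differential of the equivariant map $M_n\to H/\Gamma_n$, $xo\mapsto\alpha(x)\Gamma_n$, has norm at most $c$ at $o$, and hence everywhere.
Therefore
$$
\dist_H(\alpha(x),\Gamma_n)\leq c\,\ell_n(x)\qquad\text{for all }x\in G.
$$
By Lemma~\ref{lem:dense}, every element of $H$ is a limit of elements $\gamma_n\in\Gamma_n$.
As $H$ is infinite, this is absurd when $K_n$ is constant.

For varying $K_n$ we use Jordan's theorem: every finite subgroup of $\mathrm{GL}(k,\mathbb C)$ has a normal abelian subgroup of index at most a number $J(k)$ (see \cite[Thm.~1.1]{Breuillard}).
With $N=J(\dim\fa)!$, any two $N$-th powers in $\Gamma_n$ commute.
In the limit the same holds in $H$.
Every element of a one-parameter subgroup is an $N$-th power, so $\fa$ is abelian, a contradiction.
\end{proof}

\section{Diameter estimates}\label{sec:diam}

Lemma~\ref{lem:directions} gives no control on $X_n-PX_n$, so the curves $\exp(tX_n)$ need not converge.
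Taking a commutator removes this component.

\begin{proposition}\label{prop:main}
Under \eqref{eq:hypothesis}, we have $\max_S\ell_n\to0$ along a subsequence.
\end{proposition}

\begin{proof}
We may assume that $m=\dim\fs$ is positive.
Pass to a subsequence along which Lemma~\ref{lem:directions} holds for each simple ideal.

Fix such an ideal $\fa$, with $P$, $X_n$ and $X$ as in that lemma, and let $A$ be the connected subgroup with Lie algebra $\fa$.
Given $a\in A$, choose $a_n\to a$ as in Lemma~\ref{lem:dense}, and consider the curves in $S$ given by
$$
c_n(t)=(a_n,\exp tX_n),\qquad c(t)=(a,\exp tX),\qquad |t|\leq1 .
$$
By \eqref{eq:length}, $\ell_n(c_n(t))\leq2\ell_n(a_n)+2|X_n|_n\to0$.
Since $X_n-PX_n$ commutes with $\fa$, we have $(a,\exp tX_n)=(a,\exp tPX_n)$.
As the commutator map is uniformly continuous on $G\times G$, it follows that $c_n\to c$ uniformly.

We have $c(0)=e$ and $c'(0)=\Ad(a)X-X$.
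These vectors span $\fa$ as $a$ runs over $A$.
Indeed, their span is nonzero because $\fa$ has trivial center, and it is an ideal of $\fa$ because, for $b\in A$,
$$
\Ad(b)\big(\Ad(a)X-X\big)=\big(\Ad(ba)X-X\big)-\big(\Ad(b)X-X\big).
$$
Using all the simple ideals, we can therefore select $m$ such curves $c^1,\dots,c^m$ whose velocities at $0$ form a basis of $\fs$.
Define continuous maps $F,F_n:[-1,1]^m\to S$ by
$$
F(t)=c^1(t_1)\cdots c^m(t_m),\qquad F_n(t)=c_n^1(t_1)\cdots c_n^m(t_m).
$$
Then $F_n\to F$ uniformly, and $\delta_n:=\max(\ell_n\circ F_n)\to0$ by \eqref{eq:length}.
Moreover, $F$ is smooth, $F(0)=e$, and $dF_0$ is invertible.

Let $D_r\subset\R^m$ be the closed ball of radius $r$ about $0$.
By the inverse function theorem, we can fix $r>0$ such that $F$ maps a neighborhood of $D_{2r}$ diffeomorphically onto an open subset of $S$.
For large $n$, the map $h_n=F^{-1}\circ F_n$ is defined on $D_{2r}$ and moves each point by at most $r$.
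If $s\in D_r$, then $t\mapsto s+t-h_n(t)$ sends $D_{2r}$ into itself.
By Brouwer's theorem it has a fixed point $t$, and this means that $F_n(t)=F(s)$.

Hence, for large $n$, we have $\ell_n\leq\delta_n$ on $V=F(D_r)$, a neighborhood of $e$ in $S$ that is independent of $n$.
Since $S$ is compact and connected, $S=V^L$ for some integer $L$.
By \eqref{eq:length}, $\max_S\ell_n\leq L\delta_n\to0$.
\end{proof}

\section{Proof of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:semisimple}]
If there were no such $C$, rescaling would give $G$-invariant metrics $g_n$ on $G/K$ with $\diam(G/K,g_n)=1$ and $\lambda_1(G/K,g_n)\to\infty$.
Here $S=G$, so $\max_S\ell_n=1$ for all $n$, contrary to Proposition~\ref{prop:main}.
\end{proof}

For Theorem~\ref{thm:dimension}, it remains to account for the center of $G$.

\begin{lemma}\label{lem:torus}
For $M=G/K$ as in Section~\ref{sec:preliminaries}, we have
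$$
\diam(M)\leq\max_S\ell+\frac{2\cdot4^{\dim G}}{\sqrt{\lambda_1(M)}}.
$$
\end{lemma}

\begin{proof}
The group $T=G/SK$ is compact, connected and abelian, hence a torus of some dimension $k\leq\dim G$.
The projection $p:M\to T$ is equivariant, so it is a Riemannian submersion for a translation-invariant, hence flat, metric on $T$.
Let $R=\diam(T)$.
The fiber through $xo$ is $xSo$, and any two of its points are at distance at most $\max_S\ell$ in $M$.
Lifting minimizing geodesics of $T$ horizontally, we obtain $\diam(M)\leq R+\max_S\ell$.

Assume that $R>0$.
Multiplication by $4$ maps the closed ball of radius $R/4$ about $0\in T$ onto $T$, and its Jacobian is $4^k$.
Thus every closed ball of radius $R/4$ has Haar measure at least $4^{-k}$.
Take two such balls with centers at distance $R$, and let $B,B'$ be their preimages in $G$.
Then $\mu(B),\mu(B')\geq4^{-k}$, and $\dist(Bo,B'o)\geq R/2$ because $p$ is $1$-Lipschitz.
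Lemma~\ref{lem:sets} gives $R/2\leq4^k/\sqrt{\lambda_1(M)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dimension}]
Otherwise, there are compact connected homogeneous Riemannian $d$-manifolds $M_n$ with $\diam(M_n)=1$ and $\lambda_1(M_n)\to\infty$.
The identity component of the isometry group of $M_n$ is a transitive compact Lie group of dimension at most $d(d+1)/2$.
It is finitely covered by the product of a torus and a simply connected compact semisimple group (see \cite[Ch.~IV]{Knapp}), and there are only finitely many such products in each dimension.
Passing to a subsequence, we may thus write $M_n=(G/K_n,g_n)$ with a single group $G$.
Proposition~\ref{prop:main} and Lemma~\ref{lem:torus} now show that $\diam(M_n)\to0$ along a further subsequence, a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Breuillard}
E.~Breuillard, \emph{An exposition of Jordan's original proof of his theorem on finite subgroups of $\mathrm{GL}_n(\mathbb C)$}, Model Theory \textbf{2} (2023), no.~2, doi:10.2140/mt.2023.2.429.

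\bibitem{EGS18}
N.~Eldredge, M.~Gordina, L.~Saloff-Coste, \emph{Left-invariant geometries on $\mathrm{SU}(2)$ are uniformly doubling}, Geom. Funct. Anal. \textbf{28} (2018), 1321--1367.

\bibitem{Gelander}
T.~Gelander, \emph{Limits of finite homogeneous metric spaces}, Enseign. Math. (2) \textbf{59} (2013), 195--206.

\bibitem{Goto}
M.~Goto, \emph{On an arcwise connected subgroup of a Lie group}, Proc. Amer. Math. Soc. \textbf{20} (1969), 157--162.

\bibitem{GromovMilman}
M.~Gromov, V.~D.~Milman, \emph{A topological application of the isoperimetric inequality}, Amer. J. Math. \textbf{105} (1983), 843--854.

\bibitem{Knapp}
A.~W.~Knapp, \emph{Lie groups beyond an introduction}, 2nd ed., Progr. Math. \textbf{140}, Birkh\"auser, 2002.

\bibitem{Lauret-SU2}
E.~A.~Lauret, \emph{The smallest Laplace eigenvalue of homogeneous $3$-spheres}, arXiv:1801.04259.

\bibitem{Lauret-natred}
E.~A.~Lauret, \emph{On the smallest Laplace eigenvalue for naturally reductive metrics on compact simple Lie groups}, Proc. Amer. Math. Soc. \textbf{148} (2020), 3375--3380.

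\bibitem{Lauret-groups}
E.~A.~Lauret, \emph{Diameter and Laplace eigenvalue estimates for left-invariant metrics on compact Lie groups}, arXiv:2004.00350.

\bibitem{Lauret-hom}
E.~A.~Lauret, \emph{Diameter and Laplace eigenvalue estimates for compact homogeneous Riemannian manifolds}, arXiv:2007.07199, version of February 2021.

\bibitem{Li80}
P.~Li, \emph{Eigenvalue estimates on homogeneous manifolds}, Comment. Math. Helv. \textbf{55} (1980), 347--363.

\bibitem{Souris}
N.~P.~Souris, \emph{Uniform doubling on compact homogeneous spaces with cyclic Lie brackets}, arXiv:2609.06765.

\bibitem{Turing}
A.~M.~Turing, \emph{Finite approximations to Lie groups}, Ann. of Math. (2) \textbf{39} (1938), 105--111.

\bibitem{vdW}
B.~L.~van der Waerden, \emph{Stetigkeitss\"atze f\"ur halbeinfache Liesche Gruppen}, Math. Z. \textbf{36} (1933), 780--786.

\bibitem{Yamabe}
H.~Yamabe, \emph{On an arcwise connected subgroup of a Lie group}, Osaka Math. J. \textbf{2} (1950), 13--14.

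\end{thebibliography}

\end{document}
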